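\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator*{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Edge Lengths in the Euclidean Assignment Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent samples of $n$ uniform points in the unit cube of dimension $d\ge3$ are matched so that the total Euclidean length is minimal. The average edge is known to be of order $n^{-1/d}$. Control of individual edges has so far required a strictly convex cost, which leaves out this classical case. We prove that an edge is longer than $Rn^{-1/d}$ with probability at most $K\exp(-cR^{d-2})$, uniformly in $n$. Hence the shortest matching has a cost of optimal order for every power of the distance, and its longest edge is $O(n^{-1/d}(\log n)^{1/(d-2)})$ with high probability. We also show that this edge is of strictly larger order than the longest edge of the bottleneck matching. The main step is a large-scale regularity estimate for the Kantorovich potential, in which the randomness of the points supplies the convexity that the cost lacks.
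\end{abstract}

\section{Introduction}

A basic open question about the Euclidean assignment problem is how long the edges of the optimal matching are. Take $n$ red and $n$ blue points, independent and uniform in $[0,1]^d$ with $d\ge3$, and pair them so as to minimize the sum of the distances. The total length is of order $n^{1-1/d}$, so the average edge is comparable to the spacing of the points. This does not prevent a small fraction of the edges from being very long. The cost itself does nothing to discourage them, since it charges the same for one long edge as for many short ones laid end to end. To our knowledge, it has not even been shown that the mean squared edge length is of order $n^{-2/d}$. The aim of this paper is to bound all moments, and the longest edge as well.

For the cost $|x-y|^p$, the size of the optimal value is well understood. Its study goes back to \citet{akt}. For $d\ge3$ the rescaled value converges by \citet{dy} when $p=1$, by \citet{bb} when $p<d/2$, and by \citet{gt} for all $p\ge1$. \citet{sy} showed that the best possible longest edge, attained by the bottleneck matching, is of order $(\log n/n)^{1/d}$. These results use a different matching for each exponent. What the $p$-optimal matching achieves for a larger exponent is a question of regularity. For $p>1$, a long edge forces many other edges to be long, which underlies the $L^\infty$ estimate of \citet{bjr}. For $p=2$, \citet{gho} developed a large-scale regularity theory. \citet{dmt} used edge bounds to prove concentration of the cost. They put forward a $p\to q$ transfer principle, according to which the $p$-optimal matching should have a $q$-cost of optimal order for $q>p$. Building on this, \citet{gkt} developed a large-scale regularity theory for $p$-transport and obtained concentration for all $p\ge2$. These approaches to edge lengths rest on the strict convexity of the cost. For $p=1$, \citet{hol} constructed a translation-invariant minimal matching of two Poisson processes by minimizing the mean edge length; see also \citet{hjw}. That construction controls the first moment only.

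This paper proves the transfer principle at $p=1$, for all $q$ and all $d\ge3$, together with a tail bound of exponent $d-2$. Along an edge the Kantorovich potential has slope exactly one, and we show that at large scales its slope is small. To this end we average the dual problem over the randomness and obtain a deterministic functional that the potential almost maximizes. This functional is strongly concave up to a small error, because the red points can be shifted without changing their law. We then compare the potential with its own translates. Passing regularity down the scales from a homogenized problem is the scheme of \citet{al} and, for random functionals, of \citet{as}. The comparison with translates belongs to the Hilbert--Haar theory \citep{st}, and the iteration over level sets is due to \citet{dg}. In contrast to the usual setting, we need neither an upper bound on the curvature of the functional nor a rate of convergence to a homogenized limit.

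Section \ref{sec:setup} introduces the model and the averaged dual problem. Section \ref{sec:upper} states the estimate for the potential and its consequences for the edges. A lower bound for the longest edge is given in Section \ref{sec:lower}, and Section \ref{sec:concl} concludes. Appendix \ref{app:A} states the lemmas and proves the theorems from them. Appendix \ref{app:B} proves the lemmas and corollaries.

\section{General Setup}\label{sec:setup}

\subsection{Matchings and Potentials}

Fix $d\ge3$. We work at unit density, so let $L=n^{1/d}$ and $\Lambda=[0,L]^d$. The red points $X_1,\dots,X_n$ and the blue points $Y_1,\dots,Y_n$ are independent and uniform in $\Lambda$. Dividing all lengths by $L$ returns to the unit cube. Let $\sigma$ be a measurably chosen permutation minimizing $\sum_i|X_i-Y_{\sigma(i)}|$. The segments $[Y_{\sigma(i)},X_i]$ are called \emph{edges}.

\begin{definition}
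A \emph{potential} is a $1$-Lipschitz function $\varphi$ on $\Lambda$ such that $\varphi(X_i)-\varphi(Y_{\sigma(i)})=|X_i-Y_{\sigma(i)}|$ for all $i$.
\end{definition}

Potentials exist by Kantorovich--Rubinstein duality \citep[Thm.~1.14]{vil}. Two examples indicate why the exponent $p=1$ is special.

\begin{example}
An edge of length $R$ and a short edge near its midpoint can be exchanged for two edges of length about $R/2$. The $p$-cost changes from about $R^p$ to about $2^{1-p}R^p$. For $p>1$ this is a gain, so there are no short edges near the midpoint of a long optimal edge. For $p=1$ there is no gain to leading order.
\end{example}

\begin{example}
Put red points on $\Z^d$ and match each $x$ to a blue point at $x-(N+\frac12)e_1$. The function $\varphi(x)=x_1$ is a potential for every integer $N\ge0$, although the blue point set does not depend on $N$. Thus the points in a bounded region and optimality within that region do not bound the edges there. Information has to be brought in from larger scales.
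\end{example}

We write $B(x,r)$ for a ball, $|S|$ for Lebesgue measure, $S^{+t}$ for the open $t$-neighbourhood of $S$, and $\Lip$ for the set of $1$-Lipschitz functions on $\R^d$. The pointwise median $\med(f_1,f_2,f_3)$ of three functions in $\Lip$ is again in $\Lip$. We fix a smooth even probability density $\rho$ supported in the unit ball and put $\rho_t=t^{-d}\rho(\cdot/t)$, with $f*\rho_0=f$. Unless stated otherwise, $K$ and $c$ are positive constants that depend only on $d$ and may change from line to line.

\subsection{Reflection}

To remove the boundary, we reflect the points, the edges and the potential repeatedly in the faces of $\Lambda$. Let $\pi:\R^d\to\Lambda$ be the folding map. The extended potential $\varphi\circ\pi$, again denoted by $\varphi$, belongs to $\Lip$ and has oscillation at most $\sqrt d\,L$. Let $\mu$ be the signed measure with mass $+1$ at each reflected red point and $-1$ at each reflected blue point. Let $J$ be the sum of the length measures on the reflected edges, and let $\partial_\nu$ be the derivative along an edge towards its red end. For every compactly supported Lipschitz function $g$,
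\begin{equation}\label{eq:flow}
\int g\,d\mu=\int\partial_\nu g\,dJ,\qquad\text{while}\qquad\partial_\nu\varphi=1\quad J\text{-a.e.}
\end{equation}
This is the only way in which the upper bounds use optimality.

Two auxiliary models are needed. In the \emph{Poisson model} the samples are replaced by independent Poisson processes of intensity one on $\Lambda$, which are then reflected. In the \emph{free model} they are independent Poisson processes of intensity one on $\R^d$. We denote the signed measure by $\mu$ in all cases and write $\EE^\circ$ for expectation in the free model.

\subsection{The Averaged Dual Problem}

Given a large number $a$, define the scales
\begin{equation}\label{eq:scales}
\ell=a^{5/6},\qquad b=a^4,\qquad s=a^9,
\end{equation}
and the cubes $Q_z=z+[-b/2,b/2)^d$. We measure how much the dual objective gains when a given profile may be adjusted by at most $a$.

\begin{definition}
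For $u\in\Lip$ and $\xi\in\R^d$ with $|\xi|\le1$, put
\begin{gather*}
G_z(u)=\max\Big\{\int_{Q_z}\chi\,d\mu:\ u+\chi\in\Lip,\ |\chi|\le a\text{ on }Q_z\Big\},\\
\bar G(u)=b^{-d}\,\EE^\circ G_0(u),\qquad F(\xi)=\bar G(x\mapsto\xi\cdot x).
\end{gather*}
\end{definition}

Replacing $u+\chi$ by $\med(u+\chi,u-a,u+a)$, we may take a maximizer to satisfy $|\chi|\le a$ everywhere. The function $F$ depends on $a$. We never compare different values of $a$, and all bounds on $F$ will be uniform in $a$.

\section{Upper Bounds}\label{sec:upper}

We first state the regularity estimate and then turn to the edges.

\subsection{Flatness of the Potential}

The Lipschitz constraint allows a potential to vary by $2R$ on a ball of radius $R$. It is very unlikely to use a fixed fraction of this allowance.

\begin{theorem}[Flatness]\label{thm:flat}
For every $\theta\in(0,1]$ there are $K,c>0$, depending only on $d$ and $\theta$, with the following property. For all $n\ge1$, $x_0\in\Lambda$ and $R\ge1$, outside an event of probability at most $K\exp(-cR^{d-2})$, every potential satisfies
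\[
\osc_{B(x_0,R)}\varphi\le\theta R .
\]
\end{theorem}

\begin{remark}
The proof has three parts. First, the random gain $G_z$ is close to its mean, simultaneously for all slightly smoothed profiles. Second, $\bar G$ is concave and the law of the points is translation invariant, so further smoothing can only increase the averaged gain. As a result, a mollified potential almost maximizes $\int F(\nabla u)$. Third, an almost maximizer that has small slope up to an additive error $\eta$ has nearly the same slope up to the error $\eta/4$ on a smaller ball. This step is iterated from the size of the cube down to $R$.
\end{remark}

\subsection{Edge Lengths}

Since the potential has slope one along every edge, flatness rules out long edges.

\begin{theorem}[Tail Bound]\label{thm:tail}
For all $n\ge1$, $x_0\in\Lambda$ and $R\ge1$,
\[
\PP\big[\text{some edge of length greater than $R$ meets }B(x_0,R)\big]\le K\exp(-cR^{d-2}).
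\]
\end{theorem}

Write $D_i=|X_i-Y_{\sigma(i)}|$, so that $n^{-1/d}D_i$ are the edge lengths in the unit cube.

\begin{corollary}[Moments and Longest Edge]\label{cor:mom}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] $\EE\big[n^{-1}\sum_i\exp(cD_i^{d-2})\big]\le K$. In particular, for each $q\ge1$ there is $K_q=K_q(d)$ with
\[
\EE\sum_{i=1}^n\big(n^{-1/d}D_i\big)^q\le K_q\,n^{1-q/d}.
\]
\item[(b)] With probability at least $1-K/n$ we have $\max_iD_i\le K(\log n)^{1/(d-2)}$.
\end{enumerate}
\end{corollary}

The order $n^{1-q/d}$ is that of the $q$-optimal matching, so part (a) is the $1\to q$ transfer principle. The bound also passes to infinite volume. A matching of infinite point sets is called \emph{minimal} if no rematching of finitely many edges reduces their total length.

\begin{corollary}[Poisson Matching]\label{cor:poi}
Two independent Poisson processes of intensity one in $\R^d$ admit a translation-invariant, possibly randomized, minimal perfect matching in which the longest edge meeting the unit ball exceeds $R$ with probability at most $K\exp(-cR^{d-2})$.
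\end{corollary}

\section{A Lower Bound}\label{sec:lower}

An empty ball of radius $R$ around a point produces an edge of length $R$, and has probability about $\exp(-KR^d)$. This mechanism gives the order $(\log n)^{1/d}$ of the bottleneck matching. For the linear cost there is a cheaper one. The flow between a red and a blue cluster stays close to the segment joining them, where there are too few points to relay it. Put
\[
\gamma=\frac{d^2+1}{d+1}<d .
\]

\begin{theorem}[Long Edges]\label{thm:low}
With probability tending to one as $n\to\infty$,
\[
\max_iD_i\ge c\Big(\frac{\log n}{\log\log n}\Big)^{1/\gamma}.
\]
\end{theorem}

Hence $\max_iD_i/(\log n)^{1/d}\to\infty$ in probability, and the exponent $d-2$ in Theorem \ref{thm:tail} cannot be replaced by any exponent larger than $\gamma$.

\section{Conclusion}\label{sec:concl}

In every dimension $d\ge3$, the matching of minimal Euclidean length has edge lengths with a uniformly bounded exponential moment of order $d-2$. It is therefore optimal up to a constant for every power cost, although it is not so for the bottleneck cost.

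We do not determine the exact order of the longest edge. Its logarithmic exponent lies between $(d+1)/(d^2+1)$ and $1/(d-2)$, that is, between $2/5$ and $1$ in dimension three. The proof is also limited to uniform samples, since it uses translation invariance. It does not apply in the plane, where the bound of Lemma \ref{lem:noise} on the smoothed noise is no longer small.

\appendix

\section{Lemmas and Proofs of Theorems}\label{app:A}

We use three standard facts.
\begin{enumerate}
\item[(F1)] Let $Z$ be an integrable function of a Poisson process. Suppose that adding a point changes $Z$ by at most $\beta$, and not at all unless the point lies in a fixed set of intensity $v$. Then \citep[Prop.~3.1]{wu}
\[
\PP[|Z-\EE Z|\ge t]\le2\exp\big(-c\min\{t^2/(\beta^2v),\,t/\beta\}\big).
\]
\item[(F2)] For $t\le D$, the $1$-Lipschitz functions on a cube of side $D$ that vanish at its centre have a $t$-net in the supremum norm with at most $\exp(K(D/t)^d)$ elements \citep[Thm.~2.7.1]{vw}.
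\item[(F3)] For $\lambda\ge1$ we have $|S^{+\lambda t}|\le K\lambda^d|S^{+t}|$. This follows by taking a maximal $2t$-separated subset of $S$.
\end{enumerate}
For a ball or cube $S$ of diameter $D\ge1$, and $t\in\{0\}\cup[1,D]$, define
\[
\|\mu\|_{S,t}=\sup\Big\{\Big|\int_Sf*\rho_t\,d\mu\Big|:\ f\in\Lip,\ |f|\le D\text{ on }S\Big\}.
\]
In the Poisson model, let $m(S)$ be the largest number of points of $S$ with the same image under $\pi$, so that $m(S)\le K(1+D/L)^d$. In the free model put $m(S)=1$. Finally, let
\[
\Delta(z)=\sup_{f\in\Lip}\Big|b^{-d}G_z(f*\rho_\ell)-\bar G\big((f*\rho_\ell)(z+\cdot)\big)\Big| .
\]

\subsection{Lemmas}

\begin{lemma}\label{lem:noise}
In the Poisson model and in the free model,
\[
\EE\|\mu\|_{S,t}\le K\,m(S)^{1/2}D^d(1+t)^{1-d/2}.
\]
\end{lemma}

\begin{lemma}\label{lem:unif}
$\EE^\circ\Delta(z)\le Ka^{-1/6}$.
\end{lemma}

\begin{lemma}\label{lem:F}
\begin{enumerate}
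\item[(i)] $\bar G$ is concave on $\Lip$, is unchanged by adding constants, and satisfies $0\le\bar G\le K$ and $|\bar G(u)-\bar G(u')|\le4\sup_{Q_0}|u-u'|$.
\item[(ii)] For $|\xi|,|\xi'|\le1$,
\[
2F\Big(\frac{\xi+\xi'}2\Big)-F(\xi)-F(\xi')\ge c|\xi-\xi'|^2-\frac Ka .
\]
\end{enumerate}
\end{lemma}

The remaining lemmas concern a single scale. Fix $x_0$ and write $B_t=B(x_0,t)$. Let $M\ge M_1$, where $M_1=M_1(d)$ is sufficiently large, and suppose that
\begin{equation}\label{eq:par}
a=M^{12d},\qquad\varepsilon=M^{-d-2},\qquad r\ge a^{30},\qquad\eta=r/M\le4\sqrt d\,L .
\end{equation}
Put $B=B_{3r/4}$, and let $\mathcal A$ be the set of points within distance $s^2$ of $\partial B$. For a sufficiently large $K_1=K_1(d)$, let $\mathcal E(r,M)$ be the event that
\begin{enumerate}
\item[(E1)] $\|\mu\|_{B,\ell}\le\varepsilon r^d$;
\item[(E2)] $\int_B\Delta(z)\,dz\le\varepsilon r^d$;
\item[(E3)] $s|\mu|(\mathcal A)\le\varepsilon r^d$ and $|\mu|(B_r)\le K_1r^d$;
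\item[(E4)] $\|\mu\|_{B(y,3\eta),0}\le K_1\eta^d$ for all $y\in B_r\cap(\eta/\sqrt d)\Z^d$.
\end{enumerate}
We say that $\varphi$ satisfies $H(\theta,\eta,r)$ if
\[
\varphi(x)-\varphi(y)\le\theta|x-y|+\eta\qquad\text{for all }x,y\in B_r .
\]

\begin{lemma}\label{lem:good}
For the samples of size $n$, the event $\mathcal E(r,M)$ fails with probability at most $Kr^{2d}\exp(-c\,r^{d-2}M^{-4d-4})$.
\end{lemma}

In Lemmas \ref{lem:flux} to \ref{lem:step} we assume that $\mathcal E(r,M)$ occurs and that $\varphi$ is a potential satisfying $H(\theta,\eta,r)$ with $0\le\theta\le1/2$. We put $u=\varphi*\rho_\ell*\rho_s$.

\begin{lemma}\label{lem:flux}
$J(S)\le K|S^{+\eta}|$ for every Borel set $S\subset B_{4r/5}$.
\end{lemma}

\begin{lemma}\label{lem:max}
Let $A\subset B_{r/2}$ be a Borel set and $g$ a Lipschitz function vanishing outside $A$. Let $\xi$ be a measurable vector field with $|\xi|\le1$ and $\xi=\nabla u$ outside $A$. If $|\nabla(u+g)-\xi|\le\tau\le1$ a.e.\ on $A$, then
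\[
\int_A\big(F(\xi)-F(\nabla u)\big)\,dx\le K\tau|A^{+\eta}|+K\varepsilon r^d .
\]
\end{lemma}

\begin{lemma}\label{lem:step}
$\varphi$ satisfies $H(\theta+M^{-1/4},\eta/4,r/4)$.
\end{lemma}

\subsection{Proofs of Theorems}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Constants in this proof may depend on $\theta$. For $k\ge0$ put
\[
r_k=4^kR,\qquad M_k=M_02^{k/(360d)},\qquad\eta_k=r_k/M_k .
\]
Choose $M_0\ge\max\{M_1,2/\theta\}$ so large that $\sum_kM_k^{-1/4}\le\theta/4$. By enlarging $K$ we may assume $R\ge M_0^{360d}$, so that $r_k\ge M_k^{360d}$ for all $k$. The sequence $\eta_k$ increases to infinity, and $\eta_{k-1}\ge\eta_k/4$.

Let $k_*$ be the least $k\ge0$ with $\eta_k\ge\sqrt d\,L$. Then $(r_k,M_k)$ satisfies \eqref{eq:par} for $1\le k\le k_*$. Every potential satisfies $H(0,\eta_{k_*},r_{k_*})$, because its oscillation is at most $\sqrt d\,L$. Suppose that $\mathcal E(r_k,M_k)$ occurs for all $1\le k\le k_*$. Applying Lemma \ref{lem:step} for $k=k_*,\dots,1$ in turn gives $H(\theta/4,R/M_0,R)$. Hence
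\[
\osc_{B_R}\varphi\le\theta R/2+R/M_0\le\theta R .
\]
Since $r_k^{d-2}\ge4^kR^{d-2}$ and $M_k^{4d+4}\le K2^k$, Lemma \ref{lem:good} bounds the exceptional probability by
\[
\sum_{k\ge1}K(4^kR)^{2d}\exp(-c2^kR^{d-2})\le K\exp(-cR^{d-2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
An edge of length greater than $R$ that meets $B(x_0,R)$ contains a segment of length $R$ inside $B(x_0,2R)$. Along this segment $\varphi$ changes by $R$. Now apply Theorem \ref{thm:flat} with radius $2R$ and $\theta=1/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Let $R=c_0(\log n/\log\log n)^{1/\gamma}$ and $t=\lceil K_0R^\gamma\rceil$. The constants $K_0$ and $c_0$ are chosen below, in this order. For large $n$ we have $t\le R^d$.

\emph{Step 1: two clusters force a long edge.} Consider a background configuration of $n-t$ red and $n-t$ blue points, with signed measure $\mu$, optimal cost $V$ and potential $\varphi$. Let $B(x_0,10R)\subset\Lambda$ and normalize $\varphi(x_0)=0$. For constants $K_2$ and $K_3$, let $C$ be the cylinder centred at $x_0$ with axis $e_1$, length $2R+2$ and radius $K_3(R^{d+1}/t)^{1/2}$. Call the background \emph{regular at $x_0$} if
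\[
|\varphi|\le R\text{ on }B(x_0,10R),\qquad\|\mu\|_{B(x_0,7R),0}\le K_2R^d,
\]
and $C$ contains at most $2|C|$ blue points. We fix $K_2$ large. Then a uniform background is regular with probability $1-o(1)$, uniformly in $x_0$. Indeed, after rescaling by a factor tending to one, the first condition follows from Theorem \ref{thm:flat}. The second follows as (E4) does in the proof of Lemma \ref{lem:good}, using the bounded density ratio noted there. The third follows from Chebyshev's inequality.

Suppose the background is regular. Let $\psi_-\le\psi_+$ be the smallest and the largest $1$-Lipschitz extension of $(x-x_0)\cdot e_1$ from $B(x_0,3R)$. Outside $B(x_0,7R)$ we have $\psi_-\le-R$ and $\psi_+\ge R$. Define $\psi=\med(\varphi,\psi_-,\psi_+)$ on $B(x_0,10R)$ and $\psi=\varphi$ elsewhere. Then $\psi\in\Lip$, and $\psi=\varphi$ outside $B(x_0,7R)$. Therefore $\int_\Lambda\psi\,d\mu\ge V-2K_2R^d$.

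Now add $t$ red points in $B(x_0,1)$ and $t$ blue points in $B(x_0-2Re_1,1)$. The new optimal cost is at most $V+t(2R+2)$. The new dual value of $\psi$ is at least $V-2K_2R^d+t(2R-2)$. Hence the nonnegative slacks $|x-y|-\psi(x)+\psi(y)$ of the new optimal edges add up to at most $KR^d$.

Assume that all these edges have length at most $R$. Each added red point $x$ is then matched to a background blue point $y\in B(x_0,3R)$. Writing $x-y=(z_1,z_\perp)$, the slack of this edge is
\[
|x-y|-z_1\ge|z_\perp|^2/(2R).
\]
At least $t/2$ of these slacks are at most $KR^d/t$. For a suitable $K_3$, independent of $K_0$, the corresponding blue points lie in $C$. By the definition of $\gamma$,
\[
t/2\le2|C|\le KR\,(R^{d+1}/t)^{(d-1)/2}\le KK_0^{-(d-1)/2}R^\gamma .
\]
This is false for large $K_0$. Hence some edge is longer than $R$.

\emph{Step 2: such clusters occur.} Choose at least $cn/R^d$ disjoint balls $B(x_0,10R)\subset\Lambda$. Call a centre \emph{marked} if $B(x_0,1)$ contains exactly $t$ red points and no blue point, and $B(x_0-2Re_1,1)$ contains exactly $t$ blue points and no red point. By the multinomial formula, each centre is marked with the same probability $p_n\ge\exp(-Kt\log t)$, and two given centres are both marked with probability $(1+O(t^2/n))p_n^2$. For small $c_0$, the number $N$ of marked centres therefore satisfies $\EE N\ge n^{1/2}$, and $N/\EE N\to1$ in probability.

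Given that $x_0$ is marked, the other points form a uniform background conditioned to avoid two unit balls. This conditioning event has probability at least $c$, so the background is regular at $x_0$ with conditional probability $1-o(1)$. The expected number of marked centres with irregular background is thus $o(\EE N)$. With probability tending to one, Step 1 applies at some centre.
\end{proof}

\section{Additional Proofs}\label{app:B}

\subsection{Proofs of Lemmas}

\begin{proof}[Proof of Lemma \ref{lem:noise}]
Write $m=m(S)$, and let $\mu_S$ be the restriction of $\mu$ to $S$. The two colours have the same intensity, so $\int k\,d\mu_S$ has mean zero for each bounded function $k$. By the Cauchy--Schwarz inequality over reflected copies,
\begin{equation}\label{eq:var}
\EE\Big(\int k\,d\mu_S\Big)^2\le2m\int k^2\,dx .
\end{equation}
Since $\rho-\rho_2$ has integral zero, it is the divergence of a smooth compactly supported field $W$. Thus $\rho_j-\rho_{2j}=\operatorname{div}W_j$, where $W_j=j^{1-d}W(\cdot/j)$ has $L^2$ norm $Kj^{1-d/2}$.

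Let $t\ge1$, and let $T$ be the first of the numbers $t,2t,4t,\dots$ that is at least $D$. Write $\rho_t=\rho_T+\sum_j(\rho_j-\rho_{2j})$, where $j$ runs over the earlier ones. Integration by parts gives
\[
\|\mu\|_{S,t}\le KD\int|\rho_T*\mu_S|\,dx+\sum_j\int|W_j*\mu_S|\,dx .
\]
All integrands are supported in a set of volume $KD^d$. By \eqref{eq:var}, the expectation is at most $Km^{1/2}D^d\big(D^{1-d/2}+\sum_jj^{1-d/2}\big)$. As $d\ge3$, this proves the claim for $t\ge1$. For $t=0$, use $\|\mu\|_{S,0}\le\|\mu\|_{S,1}+|\mu|(S)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:unif}]
Take $z=0$ and write $Q=Q_0$ and $G=G_0$. An admissible $\chi$ is $2$-Lipschitz and bounded by $a$ on $Q$, and $\chi=0$ is admissible. Hence
\begin{equation}\label{eq:Gb}
0\le G(u)\le2\|\mu\|_{Q,0}.
\end{equation}
Let $f,f'\in\Lip$ satisfy $|f-f'|\le\ell$ on $Q^{+\ell}$, and put $u=f*\rho_\ell$ and $u'=f'*\rho_\ell$. Let $\chi$ be a maximizer for $u$, and put $\chi'=(1-\ell/a)(u+\chi-u')$. Then $u'+\chi'$ is a convex combination of $u+\chi$ and $u'$, and $|\chi'|\le(1-\ell/a)(a+\ell)\le a$ on $Q$. So $\chi'$ is admissible for $u'$. By this and the symmetric argument,
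\[
|G(u)-G(u')|\le2(\ell/a)\|\mu\|_{Q,0}+2\|\mu\|_{Q,\ell}.
\]
By Lemma \ref{lem:noise}, the right side has mean at most $K(a^{-1/6}+\ell^{1-d/2})b^d\le Ka^{-1/6}b^d$.

Since $G$ is unchanged by adding constants, it remains to bound the maximum over a net. By (F2), the net can be chosen with at most $e^{KN}$ elements, where $N=(b/\ell)^d$. Adding a point of $Q$ changes $G(u)$ by at most $a$. By (F1) and a union bound, the maximum of $|G-\EE^\circ G|$ over the net has mean at most
\[
K\big(ab^{d/2}N^{1/2}+aN\big)\le Ka\ell^{-d/2}b^d\le Ka^{-1/4}b^d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:F}]
Consider (i), and again write $Q=Q_0$. The admissible pairs $(u,\chi)$ form a convex set and the objective is linear, which gives concavity. Invariance under constants is clear, and boundedness follows from \eqref{eq:Gb} and Lemma \ref{lem:noise}. If $\chi$ is a maximizer for $u$, then $\chi'=\med(u+\chi,u'-a,u'+a)-u'$ is admissible for $u'$. On $Q$ it differs from $\chi$ by at most $2\sup_Q|u-u'|$. Since $\EE^\circ|\mu|(Q)=2b^d$, the last bound follows.

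Consider (ii). Work in the free model, with red set $\mathcal X$ and blue set $\mathcal Y$. Put $\xi_+=\xi$, $\xi_-=\xi'$, $\xi_0=(\xi+\xi')/2$ and $h=\lambda(\xi-\xi')$, where $\lambda\in(0,1/2]$ is chosen below. Let $G^\pm$ be the gain of the profile $\xi_\pm\cdot x$ on $Q$ for the configuration $(\mathcal X\pm h,\mathcal Y)$. This configuration has the same law as $(\mathcal X,\mathcal Y)$, so $\EE^\circ G^\pm=b^dF(\xi_\pm)$. Let $\chi_\pm$ be $1-1/a$ times a corresponding maximizer. Then $|\chi_\pm|\le a-1$ everywhere and $\psi_\pm=\xi_\pm\cdot x+\chi_\pm\in\Lip$.

Let $\delta(x)$ be the distance from $x$ to $\mathcal Y$. For $x\in\mathcal X$ and $y\in\mathcal Y$ define
\[
\alpha(x)=\frac{\psi_+(x+h)+\psi_-(x-h)}2-\frac{|h|^2}{2\delta(x)},\qquad
\beta(y)=\frac{\psi_+(y)+\psi_-(y)}2 .
\]
Since $\frac12(|z+h|+|z-h|)\le(|z|^2+|h|^2)^{1/2}\le|z|+|h|^2/(2|z|)$, we have $\alpha(x)-\beta(y)\le|x-y|$. Moreover,
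\[
\alpha(x)-\xi_0\cdot x=\frac{\chi_+(x+h)+\chi_-(x-h)}2+\frac\lambda2|\xi-\xi'|^2-\frac{|h|^2}{2\delta(x)}\le a,
\]
and $|\beta(y)-\xi_0\cdot y|\le a$. Consequently the function
\[
\psi(x)=\med\Big(\inf_{y\in\mathcal Y}\{\beta(y)+|x-y|\},\ \xi_0\cdot x-a,\ \xi_0\cdot x+a\Big)
\]
belongs to $\Lip$, with $\psi\ge\alpha$ on $\mathcal X$ and $\psi\le\beta$ on $\mathcal Y$. Use $\psi-\xi_0\cdot x$ as a competitor for the profile $\xi_0\cdot x$. The sum of $\chi_\pm(x\pm h)$ over $x\in\mathcal X\cap Q$ is a sum over the points of $\mathcal X\pm h$ in $Q\pm h$. Replacing $Q\pm h$ by $Q$ costs at most $Kab^{d-1}$ in mean. Hence
\[
F(\xi_0)\ge\Big(1-\frac1a\Big)\frac{F(\xi)+F(\xi')}2+\frac\lambda2|\xi-\xi'|^2\Big(1-\lambda\,\EE^\circ\frac1{\delta(0)}\Big)-\frac{Ka}b .
\]
The expectation of $1/\delta(0)$ is finite. Choosing $\lambda$ small and using $F\le K$ proves (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:good}]
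We begin with the Poisson model. By \eqref{eq:par}, $m(B_{2r})\le KM^d$. Lemma \ref{lem:noise} gives
\[
\EE\|\mu\|_{B,\ell}\le KM^{d/2}a^{-5/12}r^d .
\]
If $Q_z$ lies in a single reflected copy of $\Lambda$, then $\EE\Delta(z)\le Ka^{-1/6}$ by Lemma \ref{lem:unif}. The other $z\in B$ make up a fraction at most $Kb(1/r+1/L)\le KbM/r$ of $B$, and for them $\EE\Delta(z)\le Ka$. Also, $\EE\,s|\mu|(\mathcal A)\le Ks^3r^{d-1}$. Thus the three quantities that (E1) to (E3) compare with $\varepsilon r^d$ have means at most $KM^{-2d}r^d$. This is at most $\varepsilon r^d/2$, because $d\ge3$ and $M$ is large.

Adding a point to $\Lambda$ changes each of these quantities, and also $|\mu|(B_r)$, by at most $KM^dr$. It has no effect outside $\pi(B_{2r})$, a set of volume at most $Kr^d$. By (F1), conditions (E1) to (E3) fail with probability at most $K\exp(-c\,\varepsilon^2M^{-2d}r^{d-2})$.

For each of the at most $KM^d$ balls in (E4), the multiplicity $m$ is bounded. The mean of the norm is therefore at most $K\eta^d$, and (F1) with $\beta=K\eta$ and $v=K\eta^d$ gives the failure probability $2\exp(-c\eta^{d-2})$. Altogether, the Poisson probability of failure is at most $KM^d\exp(-c\,r^{d-2}M^{-4d-4})$.

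To return to samples of size $n$, note that the event depends only on the points in $U=\pi(B_{2r})$. Suppose $|U|\le n/2$. The law of each sample restricted to $U$ has density
\[
\frac{\PP[\mathrm{Poi}(n-|U|)=n-k]}{\PP[\mathrm{Poi}(n)=n]}\le K
\]
with respect to the Poisson law, where $k$ is the number of points in $U$. If instead $|U|>n/2$, then $n\le Kr^d$, and we condition on both Poisson counts being $n$, an event of probability at least $c/n$. In either case the probability increases by a factor of at most $Kr^d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
The function $\tilde\varphi(x)=\inf_{y\in B_r}\{\varphi(y)+\theta|x-y|\}$ is $\frac12$-Lipschitz, and $|\varphi-\tilde\varphi|\le\eta$ on $B_r$ by $H(\theta,\eta,r)$. Let $y\in(\eta/\sqrt d)\Z^d$ be within distance $\eta/2$ of $S$, and put $\omega(x)=\frac12(|x-y|-\eta)_+$. Define $\psi=\med(\varphi,\tilde\varphi-\omega,\tilde\varphi+\omega)$ on $B_r$ and $\psi=\varphi$ elsewhere. Then $\psi=\varphi$ outside $B(y,3\eta)$, so $\psi\in\Lip$. On $B(y,\eta)$ we have $\psi=\tilde\varphi$. By \eqref{eq:flow} and (E4),
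\[
\tfrac12J(B(y,\eta))\le\int(1-\partial_\nu\psi)\,dJ=\int(\varphi-\psi)\,d\mu\le2K_1\eta^d .
\]
The balls $B(y,\eta)$ cover $S$, and there are at most $K|S^{+\eta}|/\eta^d$ of them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:max}]
Normalize $\varphi(x_0)=0$. By \eqref{eq:scales} and \eqref{eq:par}, the numbers $1/a$, $b^2/s=1/a$ and $s/r$ are all at most $\varepsilon$.

\emph{Step 1: an upper bound for the value of $\varphi$.} Put $u_0=\varphi*\rho_\ell$. Then $\chi=\varphi-u_0$ is bounded by $\ell\le a$, so it is admissible for $G_z(u_0)$ for every $z$. The function $x\mapsto b^{-d}\int_B1_{Q_z}(x)\,dz$ takes values in $[0,1]$ and equals $1_B$ outside $\mathcal A$. By (E1), (E3) and then (E2),
\[
\int_B\varphi\,d\mu\le b^{-d}\int_BG_z(u_0)\,dz+K\varepsilon r^d\le\int_B\bar G(u_0(z+\cdot))\,dz+K\varepsilon r^d .
\]
By Lemma \ref{lem:F}(i) and Jensen's inequality,
\[
\int\rho_s(y)\,\bar G(u_0(z-y+\cdot))\,dy\le\bar G(u(z+\cdot)).
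\]
Integrate this over $z\in B$. As $\bar G$ is bounded, the integral of the left side differs from $\int_B\bar G(u_0(z+\cdot))\,dz$ by at most $Ksr^{d-1}$. The second derivatives of $u$ are bounded by $K/s$, so on $Q_z$ the function $u$ is within $Kb^2/s$ of its tangent plane at $z$. Lemma \ref{lem:F}(i) now gives
\begin{equation}\label{eq:up}
\int_B\varphi\,d\mu\le\int_BF(\nabla u)\,dx+K\varepsilon r^d .
\end{equation}

\emph{Step 2: a competitor.} Put $v=(u+g)*\rho_s*\rho_\ell$ and $\bar\xi=\xi*\rho_s*\rho_\ell$. Then $|\bar\xi|\le1$, the field $\bar\xi$ is $(K/s)$-Lipschitz, and
\begin{equation}\label{eq:vxi}
|\nabla v-\bar\xi|\le\tau1_{A^{+2s}}.
\end{equation}
Since $u+g$ is $2$-Lipschitz and bounded by $Kr$ on $B_r$, (E1) gives $|\int_Bv\,d\mu|\le K\varepsilon r^d$. Since $F$ is concave and bounded,
\[
\int_BF(\bar\xi)\,dx\ge\int_BF(\xi)\,dx-Ksr^{d-1}.
\]
Let $\chi_z$ be a maximizer for $G_z(\bar\xi(z)\cdot x)$, and let $\vartheta_z(x)=\min\{1,a^{-2}\operatorname{dist}(x,\R^d\setminus Q_z)\}$. Then
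\begin{equation}\label{eq:cell}
\int\vartheta_z\chi_z\,d\mu\ge G_z(\bar\xi(z)\cdot x)-a\int_{Q_z}(1-\vartheta_z)\,d|\mu| .
\end{equation}
Sum the right side over $z\in\mathcal Z\cap B$, where $\mathcal Z$ is a uniformly random translate of $b\Z^d$. Linear functions are unchanged by convolution with $\rho_\ell$, so the average over $\mathcal Z$ is at least
\[
\int_BF(\bar\xi)\,dz-\int_B\Delta\,dz-K\frac{a^3}b\,|\mu|(B_r)\ge\int_BF(\xi)\,dx-K\varepsilon r^d .
\]
Fix a translate that attains this bound, and define $\psi=v+\sum_{z\in\mathcal Z\cap B}\vartheta_z\chi_z$. The parts of the cubes outside $B$ lie in $\mathcal A$. By \eqref{eq:cell} and (E3),
\begin{equation}\label{eq:lo}
\int_B\psi\,d\mu\ge\int_BF(\xi)\,dx-K\varepsilon r^d .
\end{equation}

\emph{Step 3: comparison along the edges.} Let $\nu$ be the unit direction of an edge. At almost every point $x$ of this edge in $Q_z$,
\[
\partial_\nu\chi_z\le1-\bar\xi(z)\cdot\nu\le1-\bar\xi(x)\cdot\nu+Kb/s,\qquad|\chi_z\,\partial_\nu\vartheta_z|\le1/a .
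\]
Since $0\le\vartheta_z\le1$ and $\bar\xi\cdot\nu\le1$, it follows from \eqref{eq:vxi} that
\[
\partial_\nu\psi\le1+\tau1_{A^{+2s}}+K/a\qquad J\text{-a.e.}
\]
Let $\Theta(x)=\min\{1,s^{-2}\operatorname{dist}(x,\R^d\setminus B)\}$. The function $g$ vanishes within distance $2s$ of $\mathcal A$, so $|\psi-\varphi|\le Ks$ on $\mathcal A$. By \eqref{eq:flow},
\[
\int\Theta(\psi-\varphi)\,d\mu=\int\big(\Theta(\partial_\nu\psi-1)+(\psi-\varphi)\partial_\nu\Theta\big)\,dJ\le\tau J(A^{+2s})+\frac KaJ(B).
\]
By (E3), the left side differs from $\int_B(\psi-\varphi)\,d\mu$ by at most $K\varepsilon r^d$. By Lemma \ref{lem:flux} and (F3), the right side is at most $K\tau|A^{+\eta}|+K\varepsilon r^d$. Combining this with \eqref{eq:up} and \eqref{eq:lo} proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
As an average of translates of $\varphi$, the function $u$ satisfies $H(\theta,\eta,r-2s)$. Also $|u-\varphi|\le2s\le\eta/40$. For $|x-y|>\eta M^{1/4}$, the required inequality follows at once from $H(\theta,\eta,r)$. So fix $x_1\in B_{r/4}$ and $h$ with $|h|\le\eta M^{1/4}=rM^{-3/4}$, and put
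\[
f(x)=u(x+h)-u(x)-\theta|h| .
\]
It suffices to show $f(x_1)\le\eta/5$. Assume the contrary.

Let $U=B(x_1,r/100)$ and $\zeta(x)=100\eta|x-x_1|/r$, so that $|\nabla\zeta|=100/M$. For $k\ge\eta/20$, define $w_k=(f-k-\zeta)_+$ on $U$ and $w_k=0$ elsewhere. Since $f\le\eta$ on $B_{r/2}$, the function $w_k$ is Lipschitz and has compact support in $U$. Put $A_k=\{w_k>0\}$.

\emph{Step 1: an energy estimate.} On $A_k$ let $\xi=\frac12(\nabla u+\nabla u(\cdot+h))$. Almost everywhere on $A_k$,
\[
\nabla(u+w_k/2)=\xi-\nabla\zeta/2,\qquad\nabla(u(\cdot+h)-w_k/2)=\xi+\nabla\zeta/2 .
\]
Apply Lemma \ref{lem:max} twice with $\tau=50/M$. The first time take the set $A_k$, the function $w_k/2$ and the field $\xi$. The second time take $A_k+h$, $-w_k(\cdot-h)/2$ and $\xi(\cdot-h)$. In both cases the field is extended by $\nabla u$. Adding the results gives
\[
\int_{A_k}\big(2F(\xi)-F(\nabla u)-F(\nabla u(\cdot+h))\big)\,dx\le\frac KM|A_k^{+\eta}|+K\varepsilon r^d .
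\]
By Lemma \ref{lem:F}(ii), the integrand is at least $c|\nabla f|^2-K/a$. As $\nabla w_k=\nabla f-\nabla\zeta$ on $A_k$, we obtain
\begin{equation}\label{eq:cacc}
\int|\nabla w_k|^2\,dx\le\frac KM|A_k^{+\eta}|+K\varepsilon r^d .
\end{equation}

\emph{Step 2: a Poincar\'e inequality.} For $x\in U$, telescoping gives
\[
\sum_{i=0}^{19}f(x+ih)=u(x+20h)-u(x)-20\theta|h|\le\eta .
\]
Hence $f(x+ih)\le\eta/20$, and so $w_k(x+ih)=0$, for some $0\le i\le19$. It follows that
\begin{equation}\label{eq:poin}
\int w_k^2\,dx\le\sum_{i=0}^{19}\int\big(w_k(x)-w_k(x+ih)\big)^2dx\le K|h|^2\int|\nabla w_k|^2\,dx .
\end{equation}

\emph{Step 3: iteration.} Put $N=4d+4$ and $\kappa=\eta/(10N)$. For $0\le j\le N$ let $k_j=\eta/20+j\kappa$ and $V_j=|A_{k_j}|$. The function $f-\zeta$ is $3$-Lipschitz, and is negative on $B_{r/2}\setminus U$ or zero at most there. Hence $A_{k_j}^{+\kappa/3}\subset A_{k_{j-1}}$, and (F3) gives $|A_{k_j}^{+\eta}|\le KV_{j-1}$. Moreover $w_{k_j}\ge\kappa$ on $A_{k_{j+1}}$, and $|h|^2/\kappa^2\le KM^{1/2}$. By \eqref{eq:cacc} and \eqref{eq:poin},
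\[
V_{j+1}\le KM^{-1/2}V_{j-1}+KM^{1/2}\varepsilon r^d,\qquad1\le j\le N-1 .
\]
Starting from $V_0\le Kr^d$ and applying this $2d+2$ times, we find $V_N\le KM^{-d-1}r^d$.

On the other hand, $f(x_1)>\eta/5$ and $k_N=3\eta/20$. So $A_{k_N}$ contains $B(x_1,\eta/60)$, and $V_N\ge cM^{-d}r^d$. The two bounds are incompatible when $M_1$ is large enough.
\end{proof}

\subsection{Proofs of Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:mom}]
Cover $\Lambda$ by at most $Kn$ unit balls with centres in $\Lambda$. The number of red points in each ball has second moment at most $K$. By Theorem \ref{thm:tail} and the Cauchy--Schwarz inequality, for $R\ge1$,
\[
\frac1n\sum_{i=1}^n\PP[D_i>R]\le K\exp(-cR^{d-2}).
\]
Integrating this bound gives (a). A union bound over the same balls gives $\PP[\max_iD_i>R]\le Kn\exp(-cR^{d-2})$, which proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poi}]
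Translate the matching so that an independent uniform point of $\Lambda$ becomes the origin, and regard its edges as a point process on $\R^d\times\R^d$. The red and blue points converge jointly in law to independent Poisson processes. By Theorem \ref{thm:tail}, the length of the longest edge meeting any fixed ball is tight. Along a subsequence, the edge process therefore converges in law to a perfect matching of the two limit processes. The limit is translation invariant because the origin was uniform and $L\to\infty$. Minimality is a family of closed conditions on finitely many edges, so it passes to the limit. The existence of an edge longer than $R$ that meets an open ball is an open condition, so the bound of Theorem \ref{thm:tail} passes to the limit as well.
\end{proof}

\end{document}
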